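# The mother body of planar orthogonal polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Berezin, Kuijlaars and Parra conjectured that the zeros of planar orthogonal polynomials with a real-analytic potential accumulate on a system of curves, the mother body. They singled out the Gaussian potential with several macroscopic point charges. For any number, position and strength of the charges, we prove that every limiting zero distribution is supported on finitely many analytic arcs and points. When the droplet has no holes, the whole sequence converges, and we identify the limit by a mountain-pass formula. The same formula proves the conjecture at small mass for general real-analytic potentials, under a nondegeneracy condition at the minimum. For regular droplets we obtain strong asymptotics everywhere off the mother body.

## 1. Introduction

### Setting

Let $dA$ be area measure divided by $\pi$. Fix $t>0$ and put $N=n/t$. Let $p_n$ be the orthonormal polynomial of degree $n$ in $L^2(e^{-NV}dA)$, and let $\mu_n$ be its normalized zero counting measure.

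The potential $V:\mathbb C\to(-\infty,\infty]$ is lower semicontinuous, with $V(z)/\log|z|\to\infty$ at infinity. Let $\check V$ be its largest subharmonic minorant of growth at most $2t\log|z|+O(1)$. Put
$$R=V-\check V\ge0,\qquad S^*=\{R=0\}.$$
We always assume that $V$ is real analytic, with $\partial\bar\partial V>0$, near $S^*$. Then [ST, HM]
$$\check V(z)=2\int_S\log|z-s|\,\partial\bar\partial V(s)\,dA(s)+\ell \tag{1}$$
for a constant $\ell$. The measure in (1) has mass $t$, and its compact support $S\subset S^*$ is the *droplet*. In particular $\check V$ is $C^1$, and $\nabla R=0$ on $S^*$.

Let $\Omega$ be the unbounded component of $\mathbb C\setminus S$. Call the droplet *regular* if $S=S^*$ and $\partial S$ is an analytic Jordan curve.

We write $V(\xi,w)$ for the holomorphic function with $V(z,\bar z)=V(z)$, and put $V_1=\partial_\xi V$ and $V_{12}=\partial_\xi\partial_wV$. We consider two classes of potentials.

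**Class I (point charges).** Here $t>0$ is arbitrary and
$$V=|z|^2-2\operatorname{Re}h,\qquad h(z)=\frac{\tau z^2}2+\sum_{j=1}^rc_j\log(z-a_j),$$
with $|\tau|<1$, real $c_j>0$ and distinct $a_j$. We exclude the trivial case $r=\tau=0$. In this class $V(\xi,\bar z)=\xi\bar z-h(\xi)-\overline{h(z)}$. The potentials of [BKP] are those with $\tau=0$.

**Class II (general analytic potentials).** Here $V(0)=0$ and $V>0$ elsewhere. Near $0$, $V$ is real analytic with positive definite Hessian, and $V(\xi,0)\not\equiv0$. The last condition says that the Taylor series of $V$ contains some pure power $z^k$. This class includes the cut-off polynomial potentials of Elbau and Felder [EF], other than $|z|^2$.

### Previous results

The conjecture that the zeros accumulate on curves, for real-analytic potentials and in particular for point charges, is stated in [BKP, §1]. The main known cases rest on Riemann–Hilbert analysis.

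- Balogh, Bertola, Lee and McLaughlin [BBLM] treated one charge. Related models are treated in [BGM, BFKL].
- Lee and Yang [LY] treated several microscopic charges, with $Nc_j$ fixed.
- Kieburg, Kuijlaars and Lahiry [KKL] treated two equal charges $c$ at $\pm ia$. They assume that $a^2\ge2c$, that $cN$ is an integer, and that $t$ is so small that the mother body is an interval.
- Cubic and monomial potentials were treated in [BK, KL, BS], with the area integral replaced by contour integrals.

For the cut-off area integral, Elbau [E] identified the density of zeros under the assumption that they accumulate on a tree-like graph.

For a general regular droplet, Hedenmalm and Wennman [HW] proved that
$$p_n=(N/2\pi)^{1/4}\,b\,\phi^n e^{N\mathcal Q}\,(1+o(1)) \tag{2}$$
uniformly within distance $O(\sqrt{\log n/n})$ of $\overline\Omega$. Here $\phi$ maps $\Omega$ conformally onto the exterior of the unit disc and fixes $\infty$. The functions $b$ and $\mathcal Q$ are holomorphic near $\overline\Omega\cup\{\infty\}$ and independent of $n$, the function $b$ has no zeros, and $|\phi^ne^{N\mathcal Q}|^2=e^{N\check V}$ on $\Omega$. Moreover, $|p_n|^2e^{-NV}dA$ tends to the harmonic measure of $\Omega$ at $\infty$.

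Formula (2) does not reach the zeros. Extending such asymptotics to the complement of the mother body is posed as a problem in [KKL].

### Results

**Theorem 1.** Let $V$ be in class I, with any $t>0$. Every weak limit point $\mu$ of $(\mu_n)$ is a probability measure whose support is a finite union of points and real-analytic arcs in $\mathbb C\setminus\Omega$. Off the support, its Cauchy transform satisfies an algebraic equation. On $\Omega$, the logarithmic potential of $t\mu$ equals that of the measure in (1).

To identify the limit, let $\mathcal U=\mathbb C$ in class I, and let $\mathcal U$ be a small fixed disc about $0$ in class II. For $z\in\operatorname{int}S$ and $\xi\in\mathcal U$, put
$$\mathcal D(z,\xi)=V(z)+V(\xi)-2\operatorname{Re}V(\xi,\bar z),\qquad \Phi_z(\xi)=\mathcal D(z,\xi)-R(\xi).$$
In class I this is simply $\Phi_z(\xi)=|\xi-z|^2-R(\xi)$.

The function $\Phi_z$ has a strict local minimum $0$ at $\xi=z$. Its mountain-pass level is
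$$I(z)=\inf\Big\{\max_\gamma\Phi_z:\ \gamma\text{ is a path in }\mathcal U\text{ from }z\text{ to a point where }\Phi_z<0\Big\}. \tag{3}$$
The *basin* of $z$ is the component of $\{\Phi_z<I(z)\}$ containing $z$. The *passes* of $z$ are the critical points of $\Phi_z$ on the boundary of the basin. We call $z$ *simple* if it has exactly one pass $\xi(z)$ and that pass is nondegenerate.

**Theorem 2.** Suppose that either

- $V$ is in class I and $\mathbb C\setminus S$ is connected, or
- $V$ is in class II and $t<t_0(V)$, for a suitable $t_0(V)>0$. The droplet is then regular.

Then the whole sequence $\mu_n$ converges to a probability measure $\mu$, whose support lies in a finite union of points and analytic arcs. The potential $u(z)=2t\int\log|z-s|\,d\mu(s)+\ell$ is given by
$$u=\check V\quad\text{on }\overline\Omega,\qquad u=V-I\quad\text{on }\operatorname{int}S.$$
A point $z\in\operatorname{int}S$ lies outside $\operatorname{supp}\mu$ if and only if it is simple. In that case
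$$t\int\frac{d\mu(s)}{z-s}=V_1\big(z,\overline{\xi(z)}\big). \tag{4}$$

Thus the mother body is the locus where passes tie or merge. In class I the droplet may be disconnected or singular. For the potentials of [EF], $\overline{\xi(z)}$ is a branch of the Schwarz function of $\partial S$. Hence (4) gives Elbau's description of the zero density, as a jump of the Schwarz function, without his assumption.

**Theorem 3.** Suppose that the droplet is regular.

(a) For every $V$ satisfying the standing assumptions, (2) holds uniformly in a fixed neighbourhood of $\overline\Omega$.

(b) In the setting of Theorem 2, locally uniformly on $\mathbb C\setminus\operatorname{supp}\mu$,
$$|p_n|^2=\sqrt{N/2\pi}\;\beta\,e^{Nu}\,(1+o(1)).$$
Here $\beta=|b|^2$ on $\overline\Omega$. Inside the droplet, with $\xi=\xi(z)$,
$$\beta(z)=\frac{|V_{12}(\xi,\bar z)|^2\,|\phi'(\xi)|^2}{|\partial_\xi^2\Phi_z(\xi)|\,|\phi(\xi)|^2\,|b(\xi)|^2}. \tag{5}$$
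In particular, every neighbourhood of $\operatorname{supp}\mu$ contains all the zeros of $p_n$ for large $n$.

Two questions are not settled here. One is uniqueness of the limit in class I when the droplet has holes. The other is the conjecture for the remaining analytic potentials, in particular at large $t$.

Theorem 1 is proved in §3, through a differential equation of bounded complexity. Theorems 2 and 3 are proved in §§4–6, through a formula that expresses $p_n$ inside the droplet in terms of $1/p_n$ outside it.

## 2. Basic estimates

**Lemma 4.**

(a) If $\deg q\le n$, then $|q|^2\le CN\|q\|^2e^{N\check V}$ on $\mathbb C$.

(b) Let $\xi_n\to\xi$. There are polynomials $q_n$ of degree $n$, with leading coefficient $e^{N\ell/2}$, such that $|q_n|^2\le e^{N\check V+o(N)}$ uniformly on $\mathbb C$ and $|q_n(\xi_n)|^2=e^{N\check V(\xi)+o(N)}$.

(c) Every subsequence has a further subsequence along which $\mu_n$ tends to a probability measure $\mu$ on $\mathbb C\setminus\Omega$ and
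$$N^{-1}\log|p_n|^2\to u=2t\int\log|\cdot-s|\,d\mu(s)+\ell\quad\text{in }L^1_{\rm loc}.$$
Every such *limit potential* $u$ equals $\check V$ on $\overline\Omega$.

*Proof.* (a) For $z\in S$, apply the submean inequality to $|q(\xi)e^{-N\partial V(z)(\xi-z)}|^2$ on the disc of radius $N^{-1/2}$ about $z$. This gives the bound on $S$. The maximum principle for $\log|q|^2-N\check V$ gives it elsewhere.

(b) Choose zeros in $S$ whose distribution tends to the normalized measure in (1). Then $N^{-1}\log|q_n|^2-\check V\to0$ in $L^1_{\rm loc}$, and uniformly near $\infty$. Hartogs' lemma gives the upper bound.

By the $L^1_{\rm loc}$ convergence, there are $\eta_n\to0$ with $N^{-1}\log|q_n(\xi_n+\eta_n)|^2\to\check V(\xi)$. Replace $q_n$ by $q_n(\cdot+\eta_n)$. The upper bound persists because $\check V$ is uniformly continuous.

(c) By (b), $\|q_n\|\le e^{o(N)}$. The extremal property of $p_n$ shows that its leading coefficient is at least $e^{N\ell/2-o(N)}$.

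The function $N^{-1}\log|p_n|^2-\check V$ is subharmonic on $\Omega\cup\{\infty\}$. It is at most $o(1)$ by (a), and its value at $\infty$ tends to $0$. Hence it tends to $0$ in $L^1_{\rm loc}(\Omega)$.

Compactness of subharmonic functions now gives subsequential limits $u\le\check V$ on $\mathbb C$, with equality on $\Omega$. Equality extends to $\overline\Omega$ by upper semicontinuity. Taking Laplacians gives the remaining assertions. ∎

*Remark on (2).* In [HW] the potential is $C^2$ on all of $\mathbb C$. This is no restriction here. Replace $V$ by a $C^2$ potential that equals $V$ near $S$, exceeds $\check V$ off $S$, and equals $|z|^2$ near $\infty$. By Lemma 4(a), the two norms on polynomials of degree at most $n$ agree up to a factor $1+O(e^{-cN})$. By the extremal property and Pythagoras' theorem, the two orthonormal polynomials are exponentially close in norm. Lemma 4(a) then transfers (2).

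We shall use the Cauchy transform
$$\psi_n(\xi)=\int\frac{\overline{p_n(s)}\,e^{-NV(s)}}{\xi-s}\,dA(s),\qquad \bar\partial\psi_n=\overline{p_n}\,e^{-NV},$$
which also appears in the $\bar\partial$-problem of Its and Takhtajan [IT]. If $\deg q\le n$, orthogonality gives
$$q(\xi)\psi_n(\xi)=\int\frac{q(s)\overline{p_n(s)}\,e^{-NV(s)}}{\xi-s}\,dA(s). \tag{6}$$
For $q=q_n$ from Lemma 4(b), the numerator is at most $e^{o(N)}e^{-NR(s)}$ in modulus. Since the sequence $\xi_n$ there is arbitrary, we obtain
$$|\psi_n|^2\le e^{-N\check V+o(N)}\quad\text{locally uniformly on }\mathbb C. \tag{7}$$

## 3. Proof of Theorem 1

### 3.1. A differential equation

The following dimension count is modelled on Bernstein's argument for holonomic modules.

**Lemma 5.** In class I, put $m=4r+2$. For large $n$, the polynomial $p_n$ satisfies a nontrivial homogeneous linear differential equation of order at most $m$, with polynomial coefficients of degree at most $(r+1)m$.

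*Proof.* Let $\mathcal R(k,d)$ be the space of rational functions that have order at least $k$ at each $a_j$, have no other finite poles, and are $O(z^d)$ at infinity. Its dimension is $d+1-rk$ when this number is positive.

Let $M$ be multiplication by $z$, and let $L=N^{-1}\,d/dz+h'$. Both operators map $\mathcal R(k,d)$ into $\mathcal R(k-1,d+1)$.

For large $N$, the weight vanishes to high order at each $a_j$. So for functions with poles of bounded order, integration by parts gives
$$\langle Lf,g\rangle=\langle f,Mg\rangle,\qquad\langle Mf,g\rangle=\langle f,Lg\rangle.$$

Let $i+j\le m$. Then $M^iL^jp_n\in\mathcal R(-m,n+m)$. For $g\in\mathcal R(m,n-1-m)$ we have
$$\langle M^iL^jp_n,g\rangle=\langle p_n,M^jL^ig\rangle=0,$$
because $M^jL^ig$ is a polynomial of degree less than $n$.

Thus these $(m+1)(m+2)/2$ functions lie in a space of dimension $2(r+1)m+1$. For $m=4r+2$ they must be linearly dependent. The operators $M^iL^j$ are linearly independent, so the relation is a nontrivial differential equation. Multiply it by $\prod_j(z-a_j)^m$. ∎

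### 3.2. Equations of bounded complexity

Theorem 1 follows from Lemmas 4 and 5 and the next theorem, applied with $v=u/2$.

**Theorem 6.** Let $N=N_n\to\infty$. Let $P_n$ be entire functions satisfying nontrivial homogeneous linear differential equations of bounded order, with polynomial coefficients of bounded degree. Suppose that $N^{-1}\log|P_n|\to v$ in $L^1_{\rm loc}$, where $v$ is subharmonic and $\Delta v$ has compact support.

Then $\operatorname{supp}\Delta v$ is a finite union of points and analytic arcs. Off this set, $E(z,2\partial v)=0$ for some nonzero polynomial $E$.

The passage from a differential equation to an algebraic Cauchy transform is familiar from [BR]. The regularity theory of [BBB] assumes that the support has zero area, which we do not know in advance. We therefore work with the differential equation itself.

*Proof.* Put $\delta=N^{-1}d/dz$. Write the equation as $\sum_{k\le m}e_{k,n}\delta^kP_n=0$, normalized so that the largest coefficient of the polynomials $e_{k,n}$ has modulus $1$. Along a subsequence, $e_{k,n}\to e_k$. Let
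$$E(z,w)=\sum_k e_k(z)w^k\ne0,\qquad s=\deg_wE.$$
Outside a finite set $\Sigma$, we have $e_s\ne0$, and the distinct roots $f_j(z)$ of $E(z,\cdot)$ are locally holomorphic with constant multiplicities. Put $H_j=\operatorname{Re}\int f_j\,dz$.

Let $G\subset\mathbb C\setminus\Sigma$ be a closed parallelogram in the coordinate $z$, or in a local coordinate $\log(z-z_0)$. Call $G$ *good* if, for all $i\ne j$:

- the derivative of $H_i-H_j$ in the direction of one pair of sides does not vanish on $G$;
- its tangential derivative does not vanish on the other two sides.

In that case let $z_{ij}$ be the vertex where $H_i-H_j$ is largest. Every point of $G$ is reached from $z_{ij}$ by moving along one side and then parallel to an adjacent side. On this path
$$\operatorname{Re}\big((f_i-f_j)\,dz\big)\le-\kappa|dz|, \tag{8}$$
with $\kappa=\kappa(G)>0$.

In Steps 1 and 2 we prove that, inside every good parallelogram,
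$$v=\max_j(H_j+\gamma_j)\quad\text{for some constants }\gamma_j\in[-\infty,\infty). \tag{9}$$

*Step 1: removing the derivatives of order above $s$.* On the $3\eta$-neighbourhood of $G$, for a small fixed $\eta$, divide the equation by $e_{s,n}$. It becomes $(\Lambda_0-\mathcal E)P_n=0$. Here $\Lambda_0$ is monic of order $s$ in $\delta$, with convergent coefficients. The coefficients of $\mathcal E$ are bounded by numbers $\epsilon_n\to0$.

For a monic operator $\Lambda$ of order $s$, division gives
$$\mathcal E=Q(\Lambda)\Lambda+T(\Lambda),\qquad\operatorname{ord}T(\Lambda)<s.$$
The coefficients of $Q$ and $T$ are linear in those of $\mathcal E$. They are universal polynomials in the coefficients of $\Lambda$ and their first $m$ $\delta$-derivatives. By Cauchy's estimate, these derivatives cost only a constant factor if we shrink the neighbourhood by $\eta/N$.

Define $\Lambda_{j+1}=\Lambda_0-T(\Lambda_j)$, shrinking by $\eta/N$ at each step. By induction, the coefficients of $\Lambda_j-\Lambda_{j-1}$ are at most $(C\epsilon_n)^j$ for $j\le K:=\lfloor N\rfloor$. Put $\Lambda=\Lambda_{K-1}$ and $g=\Lambda P_n$. The equation now reads
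$$g=Q(\Lambda)g-(\Lambda_K-\Lambda_{K-1})P_n.$$
We have $|P_n|\le e^{CN}$ near $G$. Iterating this identity $K$ times, with the same shrinking, gives
$$|g|\le(C\epsilon_n)^Ke^{CN}\quad\text{on }G.$$
This is superexponentially small. In particular $s\ge1$, since otherwise $g=P_n$.

By Gronwall's inequality, $Y=(P_n,\delta P_n,\dots,\delta^{s-1}P_n)$ is superexponentially close on $G$ to an exact solution of $\delta\tilde Y=A_n\tilde Y$. Here $A_n$ is the companion matrix of $\Lambda$, and it converges to the companion matrix of $E/e_s$.

*Step 2: block diagonalization.* We use the classical Riccati method. A confluent Vandermonde matrix conjugates the limit matrix holomorphically to Jordan form. Conjugate further by $\operatorname{diag}(1,\eta_n,\eta_n^2,\dots)$, with $\eta_n\to0$ slowly enough. The system becomes
$$\delta Z=\Big(\bigoplus_jf_j\,\mathrm{Id}+W\Big)Z,$$
where $W\to0$ uniformly and $\log|Z|=\log|\tilde Y|+o(N)$.

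Fix $j$. We seek a block column $X=(X_i)$ with $X_j=\mathrm{Id}$ and
$$\delta X_i=(f_i-f_j)X_i+(WX)_i-X_i(WX)_j\qquad(i\ne j).$$
The operator
$$F\mapsto N\int_{z_{ij}}^z\exp\Big(N\int_\zeta^z(f_i-f_j)\Big)F(\zeta)\,d\zeta$$
is a right inverse of $\delta-(f_i-f_j)$. By (8), its norm is at most $1/\kappa$ on functions continuous on $G$ and holomorphic inside. The contraction principle therefore gives a solution $X^{(j)}$ whose blocks with $i\ne j$ are $o(1)$.

Together, the block columns $X^{(j)}$ form a matrix $\mathrm{Id}+o(1)$. Writing $Z=\sum_jX^{(j)}y_j$, we get $\delta y_j=(f_j+o(1))y_j$. Hence, uniformly on $G$,
$$N^{-1}\log|\tilde Y|=\max_j(H_j+\gamma_{j,n})+o(1).$$
The numbers $\max_j\gamma_{j,n}$ are bounded, because $|P_n|\le e^{CN}$ and $v\not\equiv-\infty$. Along a subsequence, $N^{-1}\log|Y|$ thus converges uniformly to a function $\tilde v$ of the form in (9).

Clearly $v\le\tilde v$ inside $G$. Cauchy's estimate and Hartogs' lemma give $\tilde v(z)\le\sup_{|\zeta-z|\le\epsilon}v(\zeta)$ for every $\epsilon>0$. By upper semicontinuity, $\tilde v\le v$. This proves (9).

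*Step 3: the singular points.* Every point outside $\Sigma$ is interior to a small good parallelogram. Now let $z_0\in\Sigma$ and write $z=z_0+e^\zeta$. For $\operatorname{Re}\zeta\ll0$, each function $g_{ij}=(f_i-f_j)e^\zeta$ is a nonzero convergent Laurent series in $e^{\zeta/q}$, for some integer $q$, with finite principal part.

Fix an angle $\theta_0$. The leading terms show that there is a nonreal direction $\omega$ such that no $\operatorname{Re}(g_{ij}\omega)$ vanishes on a thin left half-strip about $\operatorname{Im}\zeta=\theta_0$.

Within this strip choose $\theta_1<\theta_0<\theta_2$ so that no nonconstant $g_{ij}$ has identically zero real part on either line $\operatorname{Im}\zeta=\theta_1,\theta_2$. This excludes only a discrete set of angles. On these lines the real parts are Laurent series in $e^{\operatorname{Re}\zeta/q}$, so they have no zeros far to the left.

Consider parallelograms with two sides on these lines and two sides parallel to $\omega$. Fix the right-hand side far to the left, and let the length be arbitrary. Tilt the long sides by a very small angle, depending on the length. All the nonvanishing conditions persist, and the tangential condition now holds for the constant $g_{ij}$ too. So the tilted parallelograms are good.

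Hence (9) holds on every compact subset of one fixed open half-strip about $\operatorname{Im}\zeta=\theta_0$. On each such subset we may take $\gamma_j=\inf(v-H_j)$. These constants decrease along an exhaustion, so (9) holds on the whole half-strip. Thus it holds on a sector with vertex $z_0$ around the direction $\theta_0$.

*Step 4: finiteness.* By compactness, $\operatorname{supp}\Delta v\setminus\Sigma$ is covered by finitely many small discs and sectors on which (9) holds. On each of them, $H_j$ is the real part of a convergent Puiseux series plus a multiple of a logarithm. It is therefore definable in the o-minimal structure $\mathbb R_{\rm an,exp}$.

A point of such a disc or sector lies outside the support exactly when $v$ agrees near it with a single $H_j+\gamma_j$. At such a point $2\partial v=f_j$. So the support is definable and has empty interior. By analytic cell decomposition in $\mathbb R_{\rm an,exp}$ [DM], such a planar set is a finite union of points and analytic arcs. ∎

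## 4. The geometry of the mountain pass

### 4.1. Small droplets

**Lemma 7.** In class II, as $t\to0$, we have $S^*\subset\{|z|\le C\sqrt t\}$ and $\check V\to0$ in $C^1_{\rm loc}$. For small $t$ the droplet is regular.

*Proof.* We have $V\le Ct$ on $|z|\le\sqrt t$. The maximum principle gives
$$0\le\check V\le Ct+2t\log^+(|z|/\sqrt t).$$
Since $V\ge c\log(1+|z|^2)$, this gives the bound on $S^*$. Then (1) gives $\nabla\check V=O(\sqrt t)$.

For regularity we use Caffarelli's monotonicity argument [C]. The rescaled potentials $V(\sqrt t\,z)/t$ converge smoothly on compact sets to a positive definite quadratic form. Hence $R_t(z)=R(\sqrt t\,z)/t$ converges locally uniformly to the corresponding function $R_0$. The convergence holds in $C^1_{\rm loc}$ because the Laplacians are bounded.

The function $R_0$ is that of the elliptic Ginibre ensemble. It vanishes exactly on a solid ellipse and grows quadratically off its boundary. On $\{R_t>0\}$ we have $\Delta R_t=F_t$, where $F_t$ tends in $C^1_{\rm loc}$ to a constant $F_0>0$.

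Near a boundary point of the ellipse, $\partial_eR_0-R_0\ge0$ for all unit vectors $e$ close to the outer normal. Let $y$ be near that point, with $R_t(y)>0$. For small $t$, the function
$$\partial_eR_t-R_t+\tfrac18F_0|\cdot-y|^2$$
is superharmonic on the part of $\{R_t>0\}$ in a disc of small fixed radius about $y$. It is nonnegative on the boundary of that set. Hence $\partial_eR_t(y)\ge R_t(y)$.

The same argument with $e=0$ shows that $R_t$ vanishes on any given compact subset of the interior of the ellipse. So $\{R_t=0\}$ is bounded by a Lipschitz Jordan curve, and $S=S^*$. A Lipschitz free boundary in an obstacle problem with positive analytic right-hand side is analytic [C, KN]. ∎

### 4.2. Charts and reflection

We use definition (3) in three situations:

1. class I, with $\mathcal U=\mathbb C$;
2. class II with small $t$, with $\mathcal U$ a small disc about $x_0=0$;
3. any regular droplet, with $\mathcal U$ a small disc about a point $x_0\in\partial S$.

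We call the last two *local charts*. We take them so small that $V_{12}\neq0$, that $V_1(\xi,\cdot)$ is injective, and that $\mathcal D(z,\cdot)$ is strictly convex with minimum $0$ at $z$. In class I these properties hold globally.

In local charts we need the analytic Bergman kernel theorem. It is due to Rouby–Sjöstrand–Vũ Ngọc and to Deleporte, and we use the version in [DHS, Theorem 1.1].

> For a sufficiently small disc $\mathcal U$ about $x_0$, there are a neighbourhood $\mathcal U'$ of $x_0$, a constant $c_0>0$, and holomorphic functions $k_N\to V_{12}$ with the following property. Put $K_N(\xi,z)=Nk_N(\xi,\bar z)e^{NV(\xi,\bar z)}$. Then, for holomorphic $q$ and $z\in\mathcal U'$,
> $$\overline{q(z)}=\int_{\mathcal U}K_N(\xi,z)\,\overline{q(\xi)}\,e^{-NV(\xi)}dA(\xi)+O\big(e^{N(V(z)-c_0)/2}\big)\|q\|. \tag{10}$$

The estimate in [DHS] is in $L^2$. The pointwise form follows by the submean inequality, and the domain of integration may be shrunk because $\mathcal D(z,\xi)\asymp|z-\xi|^2$. Neither $\mathcal U'$ nor $c_0$ depends on $t$. In class I we put $k_N=1$.

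Define the *reflection* $\sigma$ on $\mathcal U$ by
$$V_1\big(\xi,\overline{\sigma(\xi)}\big)=\partial\check V(\xi).$$
In local charts this equation is solvable because $\partial\check V$ is close to $\partial V(x_0)$. In class I it reads $\bar\sigma=h'+\partial\check V$, and $\sigma$ is a continuous self-map of the Riemann sphere.

The map $\sigma$ is the identity on $S^*$ and is antimeromorphic off $S$. In situation 3 it is therefore the Schwarz reflection in $\partial S$ on $\mathcal U\setminus S$.

Let $z\in\mathcal U\cap\operatorname{int}S$. The function
$$\Phi_z(\xi)=V(z)-2\operatorname{Re}V(\xi,\bar z)+\check V(\xi)$$
is subharmonic on $\mathcal U$, and harmonic off $S$ and the charges. Its critical points are exactly the solutions of $\sigma(\xi)=z$. A critical point off $S$ is nondegenerate exactly when $\bar\partial\sigma\ne0$ there. The only critical point in $S^*$ is $z$.

Since $\sigma(\xi)=\xi\ne z$ on $\partial S$, the function $\Phi_z$ is not constant on any component of $\mathcal U\setminus S$. Consequently, **$z$ is the only finite local minimum of $\Phi_z$.**

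Call $z$ *confined* if $I(z)<\infty$ and there is a disc $D\Subset\mathcal U$ containing $z$ with the following property: every component of $\{\Phi_z<I(z)\}$ whose closure meets $\partial D$ contains a point where $\Phi_z<0$. In a local chart we also require $z\in\mathcal U'$ and $I(z)<c_0$.

**Lemma 8.** In situations 1 and 2, every $z\in\operatorname{int}S$ is confined. In situation 3, every $z\in\operatorname{int}S$ close to $x_0$ is confined.

*Proof.* Suppose that $|z-x_0|<\rho$ and
$$|\nabla\Phi_z|>2I(z)/\rho\quad\text{on }\ \rho\le|\xi-x_0|\le3\rho. \tag{11}$$
Then $D=\{|\xi-x_0|<2\rho\}$ has the required property. Indeed, start near $\partial D$ at a point where $\Phi_z<I(z)$. A steepest descent path of length $\rho/2$ then reaches a negative value.

In class I, as $\xi\to\infty$,
$$\Phi_z(\xi)=\operatorname{Re}(\tau\xi^2-2\bar z\xi)+2\Big(t+\sum_j c_j\Big)\log|\xi|+O(1).$$
If $(\tau,z)\ne(0,0)$, then $\Phi_z$ takes negative values, and (11) holds with $x_0=0$ and large $\rho$. Otherwise $r\ge1$, so $I(z)<\infty$. Also $\Phi_z\to+\infty$ at infinity, so any large disc works.

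In the local charts, $\Phi_z$ converges in $C^1$ to a function $\Phi$.

- In situation 2, $\Phi=-2\operatorname{Re}V(\cdot,0)$ as $t\to0$, uniformly in $z\in S$. This function is harmonic and nonconstant.
- In situation 3, $\Phi=\Phi_{x_0}$ as $z\to x_0$. At distance $y$ along the outer normal, it equals $\partial\bar\partial V(x_0)(y^2-2y^2)+o(y^2)$.

In both cases $x_0$ is an isolated critical point of $\Phi$, with $\Phi(x_0)=0$, and $\Phi<0$ on a short open segment issuing from $x_0$. Hence $I(z)\to0$, and (11) eventually holds with a fixed $\rho$. ∎

### 4.3. Basins and passes

**Lemma 9.** Let $z$ be confined, with basin $B$.

(a) The point $z$ has at least one pass, and all its passes lie outside $S^*$.

(b) The function $I$ is continuous at $z$.

(c) If $I$ is differentiable at $z$, then $\partial I(z)=\partial V(z)-V_1(z,\bar\xi)$ for every pass $\xi$.

(d) Suppose that $z$ is simple, with pass $\xi_0$. Then there is an open set $U\Subset\mathcal U$ containing $z$, with piecewise analytic boundary, such that $\Phi_z>I(z)$ on $\partial U\setminus\{\xi_0\}$. Near $\xi_0$, the boundary $\partial U$ is the steepest ascent arc through $\xi_0$. In class I, $h$ has a holomorphic branch near $\overline U$.

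*Proof.* Write $\Phi=\Phi_z$ and $I=I(z)>0$. By (3), $\Phi\ge0$ on $B$. Hence $\overline B\subset D$, and $\overline B$ contains no charge. Near a noncritical point of $\partial B$, the implicit function theorem shows that $\{\Phi\le I\}$ coincides with $\overline B$.

(a) Suppose that there is no pass. Then $\overline B$ has a relatively compact neighbourhood $O$ with $\overline O\cap\{\Phi\le I\}=\overline B$. Every path in (3) crosses $\partial O$, and $\min_{\partial O}\Phi>I$. This contradicts (3). A pass differs from $z$, so it is not in $S^*$.

(b) Upper semicontinuity follows by prefixing a short segment to a nearly optimal path.

For $z'$ near $z$, we have $\Phi_{z'}\ge I-\epsilon>0$ on $\partial B$. The only local minimum of $\Phi_{z'}$ in $B$ is $z'$, so $\Phi_{z'}\ge0$ on $B$. Every admissible path from $z'$ therefore crosses $\partial B$, and $I(z')\ge I-\epsilon$.

(c) Near a pass $\xi$ there is a holomorphic coordinate in which $\Phi=I+\operatorname{Re}\zeta^k$, with $k\ge2$. The $k$ descending sectors lie in different components of $\{\Phi<I\}$. Otherwise a Jordan curve through $\xi$ on which $\Phi\le I$ would enclose points of an ascending sector, contrary to the maximum principle.

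So some descending sector lies in a component $B'\ne B$. This component contains a point where $\Phi<0$. If it did not, confinement would make it relatively compact, and it would contain a second finite local minimum.

Thus there is an admissible path $\gamma$ on which $\Phi$ attains its maximum $I$ only at $\xi$. As $z'\to z$,
$$I(z')\le\max_\gamma\Phi_{z'}=I+2\operatorname{Re}\big[(\partial V(z)-V_1(z,\bar\xi))(z'-z)\big]+o(|z'-z|).$$
This proves (c).

(d) Now $k=2$, and exactly one descending sector lies in $B$, say the upper one.

The complement of $\overline B$ is connected. Indeed, on a bounded complementary component the maximum principle would give $\Phi\le I$. That is impossible near its noncritical boundary points. So each charge can be joined to $\infty$ by a path missing $\overline B$. We keep $\overline U$ away from these paths, which gives the branch of $h$.

Take a small half-disc $\{|\zeta|<\epsilon,\ \operatorname{Im}\zeta>0\}$. Cover $\overline B\setminus\{|\zeta|<\epsilon\}$ by finitely many small discs whose closures miss $\xi_0$ and meet $\{\Phi\le I\}$ only in $\overline B$. Let $U$ be the union of the half-disc and these discs. Then
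$$U\supset\overline B\setminus\{\xi_0\},\qquad \overline U\cap\{\Phi\le I\}=\overline B,$$
and near $\xi_0$ the boundary of $U$ is the real $\zeta$-axis. ∎

## 5. The reflection formula

**Proposition 10.** Let $z_0$ be confined and simple. Suppose that its pass $\xi_0$ lies in the unbounded component of $\mathbb C\setminus S^*$. For $z$ near $z_0$, let $\xi(z)$ be the solution of $\sigma(\xi)=z$ near $\xi_0$, and put $J(z)=\Phi_z(\xi(z))$.

Then every limit potential equals $V-J$ near $z_0$. This function is harmonic, and
$$\partial(V-J)=V_1\big(z,\overline{\xi(z)}\big).$$
If the droplet is regular, then uniformly near $z_0$, with $\beta$ given by (5),
$$|p_n|^2=\sqrt{N/2\pi}\;\beta\,e^{N(V-J)}(1+o(1)). \tag{12}$$

*Proof.* The formula for $\partial(V-J)$ holds because $\xi(z)$ is a critical point. Its right side is holomorphic because $\xi(z)$ is antiholomorphic. So $V-J$ is harmonic.

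Call a term *negligible* if it is $O(e^{N(V(z)-J(z)-\epsilon)/2})$ for some $\epsilon>0$, uniformly for $z$ near $z_0$. Take $U$ from Lemma 9(d), applied at $z_0$.

*Step 1: reproduction on $U$.* We claim that
$$\overline{p_n(z)}=\int_UK_N(\xi,z)\,\overline{p_n(\xi)}\,e^{-NV(\xi)}dA(\xi)+\text{negligible}. \tag{13}$$
We have $\mathcal D(z_0,\cdot)=\Phi_{z_0}+R$ and $R(\xi_0)>0$. Hence
$$\min_{\partial U}\mathcal D(z_0,\cdot)>I(z_0)=J(z_0). \tag{14}$$
By Lemma 4(a), the integrand in (13) is
$$O\big(N^{3/2}e^{N(V(z)-\mathcal D(z,\xi))/2}\big).$$

In a local chart, convexity gives $\mathcal D(z,\cdot)\ge\min_{\partial U}\mathcal D(z,\cdot)$ on $\mathcal U\setminus U$. So (13) follows from (10) and (14).

In class I, put $d=\operatorname{dist}(z,\partial U)$. By the mean value property, the integral over $|\xi-z|<d$ equals $(1-e^{-Nd^2})\overline{p_n(z)}$. By (14), both $e^{-Nd^2}\overline{p_n(z)}$ and the integral over the rest of $U$ are negligible. This proves (13).

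*Step 2: localization at the pass.* By Stokes' theorem, the integral in (13) equals
$$\frac1{2\pi i}\oint_{\partial U}K_N(\xi,z)\,\psi_n(\xi)\,d\xi.$$
By (7),
$$|K_N(\xi,z)\psi_n(\xi)|^2\le e^{N(V(z)-\Phi_z(\xi))+o(N)}. \tag{15}$$
Hence everything outside a short arc $\alpha\subset\partial U$ through $\xi_0$ is negligible.

Choose a disc $D_0$ about $\xi_0$ on which $R\ge2\epsilon$ and the oscillation of $\check V$ is at most $\epsilon$, for some $\epsilon>0$. Take $\alpha\subset D_0$. Define $\psi_n^\circ$ like $\psi_n$, but with $D_0$ omitted from the integral. Then $\psi_n^\circ$ is holomorphic on $D_0$, and Lemma 4(a) gives
$$|\psi_n-\psi_n^\circ|\le e^{-N(\check V/2+\epsilon)}\quad\text{on }D_0 \tag{16}$$
for large $n$. In particular (15) holds for $\psi_n^\circ$, and
$$\overline{p_n(z)}=\frac1{2\pi i}\int_\alpha K_N(\xi,z)\,\psi_n^\circ(\xi)\,d\xi+\text{negligible}. \tag{17}$$
For $z$ near $z_0$, deform $\alpha$ with fixed endpoints so that $\Phi_z|_\alpha$ has a unique, nondegenerate minimum at $\xi(z)$.

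*Step 3: the saddle contributes its full exponential size.* By Lemma 4(a), the probability measures $|p_n|^2e^{-NV}dA$ have densities at most $CNe^{-NR}$. Given a limit potential, pass to a further subsequence along which these measures converge to a probability measure $\nu$ on $S^*$. Apply (6) with $q=p_n$, and use (16). This gives
$$p_n\psi_n^\circ\longrightarrow\mathcal C(\xi):=\int\frac{d\nu(s)}{\xi-s}\quad\text{locally uniformly on }D_0. \tag{18}$$

We have $\mathcal C(\xi)\sim1/\xi$ at infinity, and $D_0$ lies in the unbounded component of $\mathbb C\setminus S^*$. So the zeros of $\mathcal C$ in $D_0$ are isolated.

Fix $z$ with $\mathcal C(\xi(z))\ne0$. By (18), $p_n$ and $\psi_n^\circ$ have no zeros near $\xi(z)$ for large $n$. There $N^{-1}\log|p_n|^2$ is harmonic, so by Lemma 4(c) it converges locally uniformly to $\check V$. Using (18) again, we can write
$$\psi_n^\circ=e^{-NG_n},\qquad G_n\text{ holomorphic},\qquad 2\operatorname{Re}G_n\to\check V.$$

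Up to imaginary constants, the phases $V(\xi,\bar z)-G_n(\xi)$ in (17) thus converge to a holomorphic function with real part $(V(z)-\Phi_z)/2$. Each phase has a nondegenerate saddle tending to $\xi(z)$, and the amplitude $k_N$ stays away from zero. Apply the saddle point method near $\xi(z)$, and (15) on the rest of $\alpha$. We obtain
$$N^{-1}\log|p_n(z)|^2\to V(z)-J(z).$$
This holds for all $z$ near $z_0$ outside a discrete set. So the limit potential equals $V-J$ near $z_0$.

*Step 4: regular droplets.* Now $\nu$ is harmonic measure, so $\mathcal C=\phi'/\phi$, which has no zeros. By (18),
$$\psi_n^\circ=\frac{\phi'}{\phi\,p_n}(1+o(1))$$
along the full sequence. Insert this and (2) into (17). The phase is then independent of $n$, and its second derivative is $-\partial_\xi^2\Phi_z$. Uniformly near $z_0$, with $\xi=\xi(z)$, the saddle point method gives
$$|p_n(z)|\sim\frac N{2\pi}\cdot\frac{|V_{12}(\xi,\bar z)|\,|\phi'(\xi)|}{(N/2\pi)^{1/4}\,|\phi(\xi)b(\xi)|}\cdot\sqrt{\frac{2\pi}{N|\partial_\xi^2\Phi_z(\xi)|}}\;e^{N(V(z)-J(z))/2}.$$
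This is (12). ∎

## 6. Proofs of Theorems 2 and 3

### Proof of Theorem 2

Since $\mathbb C\setminus S=\Omega$, we have $\mathbb C=\overline\Omega\cup\operatorname{int}S$. By Lemma 4(c), it remains to identify an arbitrary limit potential $u$ on $\operatorname{int}S$. All points there are confined, by Lemma 8.

*The set $\mathbb C\setminus S^*$ is connected.* In class II this follows from Lemma 7. In class I it suffices to show that the fixed points of $\sigma$ do not accumulate in $\Omega$.

Suppose that they accumulate at $\xi_1\in\Omega$. Put $\hat\Omega=\Omega\cup\{\infty\}$. Let $\Omega_1\subset\hat\Omega$ be the component of $\sigma^{-1}(\hat\Omega)$ containing $\xi_1$. By the identity theorem, $\sigma\circ\sigma=\mathrm{id}$ on $\Omega_1$. It follows that $\sigma(\Omega_1)\subset\Omega_1$.

The map $\sigma:\Omega_1\to\hat\Omega$ is open and proper, hence onto. Therefore $\Omega_1=\hat\Omega$, and $\sigma$ is a continuous involution of the sphere. But it reverses orientation on $\Omega$ and is the identity on $\operatorname{int}S$. This is impossible for a homeomorphism.

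Thus Proposition 10 applies at every simple point.

*Almost every point is simple.* The antiholomorphic map $\sigma$ has countably many critical values off $S$. Let $\xi_1(z)\ne\xi_2(z)$ be two of its local inverse branches. Then
$$\partial_z\big[\Phi_z(\xi_1(z))-\Phi_z(\xi_2(z))\big]=V_1(z,\bar\xi_2)-V_1(z,\bar\xi_1)\ne0.$$
So the two critical values of $\Phi_z$ agree only on a null set of $z$. Countably many pairs of branches cover all possibilities. By Lemma 9(a), almost every $z\in\operatorname{int}S$ is simple.

*Identification of the limit.* By Proposition 10, $u=V-I$ almost everywhere in $\operatorname{int}S$. Since $u$ is subharmonic and $I$ is continuous, equality holds everywhere there. The limit potential is therefore unique, and the whole sequence $\mu_n$ converges.

Proposition 10 also shows that simple points lie outside $\operatorname{supp}\mu$, and it gives (4).

Conversely, suppose that $u$ is harmonic near $z\in\operatorname{int}S$. Then $I=V-u$ is smooth there. By Lemma 9(c), every pass $\xi$ of a nearby point $z'$ solves
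$$V_1(z',\bar\xi)=\partial u(z').$$
So the pass is unique and depends antiholomorphically on $z'$. Differentiating $\sigma(\xi(z'))=z'$ shows that it is nondegenerate. Hence $z$ is simple.

*Finiteness.* In class I this is Theorem 1.

In class II, $\check V|_\Omega$ extends analytically across $\partial S$. So $\sigma$ and $(z,\xi)\mapsto\Phi_z(\xi)$ are subanalytic over the fixed closed disc $\overline D$ from Lemma 8. Consider the set of $z\in\operatorname{int}S$ for which $\Phi_z$ has, in $\overline D\setminus S$, either a degenerate critical point or two critical points with equal values. This set is bounded and subanalytic, and we have shown that it is null. It is therefore a finite union of points and analytic arcs. Together with $\partial S$, it contains $\operatorname{supp}\mu$. ∎

### Proof of Theorem 3

(a) Use a local chart at $x_0\in\partial S$, and let $z\in\operatorname{int}S$ be close to $x_0$. By Lemma 8, $z$ is confined. Its only possible pass is its Schwarz reflection in $\partial S$, which is nondegenerate. So $z$ is simple, and (12) holds near $z$.

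The harmonic function $V-J$ extends analytically across $\partial S$, and $J=O(\operatorname{dist}(z,\partial S)^2)$. Thus $V-J$ has the same Cauchy data on $\partial S$ as $\check V$. It is therefore the harmonic continuation of $\check V|_\Omega$.

By (12) and compactness of $\partial S$, the quotient of $p_n$ by the main term of (2) is locally uniformly bounded in a thin collar inside $S$. The quotient is holomorphic on the union of this collar with $\overline\Omega\cup\{\infty\}$, and it tends to $1$ on $\Omega$. The maximum principle and Vitali's theorem prove (a).

(b) Near $\overline\Omega$, use (a). At the points of $\operatorname{int}S\setminus\operatorname{supp}\mu$, use Theorem 2 and (12). The assertion about the zeros follows because $\beta>0$. ∎

## References

[BBB] J.-E. Björk, J. Borcea, R. Bøgvad, *Subharmonic configurations and algebraic Cauchy transforms of probability measures*, arXiv:0912.4650.

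[BBLM] F. Balogh, M. Bertola, S.-Y. Lee, K. T.-R. McLaughlin, *Strong asymptotics of the orthogonal polynomials with respect to a measure supported on the plane*, Comm. Pure Appl. Math. 68 (2015).

[BFKL] S.-S. Byun, P. J. Forrester, A. B. J. Kuijlaars, S. Lahiry, *Orthogonal polynomials in the spherical ensemble with two insertions*, arXiv:2503.15732.

[BGM] F. Balogh, T. Grava, D. Merzi, *Orthogonal polynomials for a class of measures with discrete rotational symmetries in the complex plane*, arXiv:1509.05331.

[BK] P. Bleher, A. B. J. Kuijlaars, *Orthogonal polynomials in the normal matrix model with a cubic potential*, Adv. Math. 230 (2012).

[BKP] S. Berezin, A. B. J. Kuijlaars, I. Parra, *Planar orthogonal polynomials as type I multiple orthogonal polynomials*, SIGMA 19 (2023), 020.

[BR] T. Bergkvist, H. Rullgård, *On polynomial eigenfunctions for a class of differential operators*, Math. Res. Lett. 9 (2002).

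[BS] P. Bleher, G. Silva, *The mother body phase transition in the normal matrix model*, arXiv:1601.05124.

[C] L. Caffarelli, *The regularity of free boundaries in higher dimensions*, Acta Math. 139 (1977); *The obstacle problem revisited*, J. Fourier Anal. Appl. 4 (1998).

[DHS] A. Deleporte, M. Hitrik, J. Sjöstrand, *A direct approach to the analytic Bergman projection*, arXiv:2004.14606.

[DM] L. van den Dries, C. Miller, *On the real exponential field with restricted analytic functions*, Israel J. Math. 85 (1994).

[E] P. Elbau, *Random normal matrices and polynomial curves*, arXiv:0707.0425.

[EF] P. Elbau, G. Felder, *Density of eigenvalues of random normal matrices*, Comm. Math. Phys. 259 (2005).

[HM] H. Hedenmalm, N. Makarov, *Coulomb gas ensembles and Laplacian growth*, Proc. London Math. Soc. 106 (2013).

[HW] H. Hedenmalm, A. Wennman, *Planar orthogonal polynomials and boundary universality in the random normal matrix model*, Acta Math. 227 (2021), 309–406.

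[IT] A. Its, L. Takhtajan, *Normal matrix models, $\bar\partial$-problem, and orthogonal polynomials on the complex plane*, arXiv:0708.3867.

[KKL] M. Kieburg, A. B. J. Kuijlaars, S. Lahiry, *Orthogonal polynomials in the normal matrix model with two insertions*, Nonlinearity 38 (2025), 065013.

[KL] A. B. J. Kuijlaars, A. López-García, *The normal matrix model with a monomial potential, a vector equilibrium problem, and multiple orthogonal polynomials on a star*, Nonlinearity 28 (2015), 347–406.

[KN] D. Kinderlehrer, L. Nirenberg, *Regularity in free boundary problems*, Ann. Scuola Norm. Sup. Pisa 4 (1977).

[LY] S.-Y. Lee, M. Yang, *Strong asymptotics of planar orthogonal polynomials: Gaussian weight perturbed by finite number of point charges*, arXiv:2003.04401.

[ST] E. B. Saff, V. Totik, *Logarithmic Potentials with External Fields*, Springer, 1997.
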